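\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,stmaryrd,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\grad}{\operatorname{grad}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tn}[1]{\interleave #1\interleave}

\begin{document}
\title[Almost Linear Time Solver for Polyharmonic Equations]{Almost Linear Time Solver for Polyharmonic Equations on Arbitrary Domains with Application to Linear Elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A randomized multilevel solver is constructed for finite element discretizations of the polyharmonic equation of any order in any dimension. On a quasi-uniform mesh with $N$ elements, it reaches relative accuracy $\varepsilon$ in the energy norm in $N^{1+o(1)}\log(1/\varepsilon)$ operations, setup included. The bound is independent of the domain, of its topology, and of the clamped part of the boundary. No mesh hierarchy is required, and no global Poincar\'e, Korn or inf-sup constant enters. The same bound is obtained for linear elasticity and for well-shaped trusses in two and three dimensions. For plates and elasticity, a second construction allows arbitrary jumps in the coefficient.
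\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a polyhedral domain with a shape regular simplicial mesh $\mathcal T_h$ of $N\geq3$ elements, and let $\Gamma$ be a union of boundary faces. This paper concerns the cost of solving the following discrete problem: Find $u_h\in V_h$ such that
\begin{equation}\label{intro:problem}
a_h(u_h,v)=\langle f,v\rangle,\qquad\forall\,v\in V_h.
\end{equation}
Here \eqref{intro:problem} is a finite element discretization of $(-\Delta)^mu=f$, with $u$ clamped on $\Gamma$ and free on the rest of the boundary. The domain is part of the input. It may have holes, thin walls and fibers at the scale of the mesh, as a porous medium or a lattice structure does.

Many discretizations are available; see \cite{HuLinWu2024} for conforming elements, \cite{WangXu2013} for nonconforming elements, and \cite{ChenHuangSunTian2026} for a hybridizable method. Gu and Huang \cite{GuHuang2025}, following \cite{ChenHuang2018,Gallistl2017}, split the three-dimensional triharmonic equation into two biharmonic equations and a tensor-valued Stokes equation, and name fast solvers as one purpose of the splitting. The stability of such a Stokes equation rests on a Helmholtz decomposition whose constant depends on $\Omega$. The optimal multigrid and auxiliary space methods for fourth-order problems \cite{Brenner1989,ZhangXu2014} are likewise analyzed on a fixed domain. We refer to \cite{HackbuschSauter1997,KornhuberYserentant1994} for multilevel methods for second-order problems on complicated domains.

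For $m=1$ the dependence on the domain can be removed altogether. Boman, Hendrickson and Vavasis \cite{BHV2008} reduced the problem to a graph Laplacian, which is solved in nearly linear time by the method of Spielman and Teng \cite{SpielmanTeng2014}. For $m\geq2$, and for linear elasticity, the corresponding reduction gives a Laplacian with matrix weights. The solver for connection Laplacians \cite{KLPSS2016} does not cover these matrices, and without geometric restrictions, matrix-weighted Laplacians and truss matrices are as hard as general linear systems \cite{KyngZhang2017}. On a general domain, nested dissection \cite{LRT1979,MTTV1998} costs $O(N^{3/2})$ operations for $d=2$ and $O(N^2)$ for $d=3$, or $O(N^{\omega(d-1)/d})$ if matrices are multiplied with exponent $\omega>2$. For well-shaped trusses, Daitch and Spielman \cite{DaitchSpielman2007} obtained $N^{5/4}$ up to logarithms in the plane. Kyng, Peng, Schwieterman and Zhang \cite{KPSZ2018} obtained $O(k^{1/3}N^{5/3})$ in three dimensions for unions of $k$ convex pieces of bounded aspect ratio. To the best of our knowledge, no bound with exponent $1+o(1)$, uniform in the domain, is known for any of these problems.

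We prove such a bound for all $m$ and $d$. If $\mathcal T_h$ is quasi-uniform, then with probability at least $1-1/N$ our algorithm solves \eqref{intro:problem} to relative accuracy $\varepsilon$ in the energy norm in
\begin{equation}\label{intro:cost}
N\exp\big(C\sqrt{\log N\log\log N}\,\big)\log(1/\varepsilon)
\end{equation}
operations; see Theorem~\ref{thm:main}. The constant $C$ depends on the type of discretization and on the quality of the mesh, but not on $\Omega$ or $\Gamma$. For $d=2$, quasi-uniformity can be replaced by a bound on the ratio of the element diameters by a fixed power of $N$.

The proof is carried out for graphs whose vertices $a$ have positions $x_a\in\mathbb R^d$ and carry polynomials $u_a$ of degree less than $m$, with the energy
\begin{equation}\label{intro:energy}
A(u)=\sum_{e=ab}\ \sum_{j=0}^{m-1}\ell_e^{2(j-m+1)}\,|\nabla^j(u_a-u_b)(x_a)|^2,\qquad \ell_e\ge|x_a-x_b|.
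\end{equation}
The lengths $\ell_e$ may vary widely, while the derivatives of highest order always have unit weight. The main point is that this class is closed under coarsening. Up to logarithmic factors, the number of edges can be divided by any $K$ at the price of a two-level condition number $K^2$. The Chebyshev iteration then calls a problem that is $K$ times smaller about $K$ times, and a suitable choice of $K$ gives \eqref{intro:cost}.

The same argument applies when the vertices carry rigid motions. It yields \eqref{intro:cost} for linear elasticity, and for well-shaped trusses with no convexity assumption. For elasticity and for $m=2$ we also give a second coarsening procedure, whose cost does not depend on the jumps of the coefficient; see Theorem~\ref{thm:contrast}.

Several ingredients are borrowed. Recursive polynomial acceleration is used in \cite{AxelssonVassilevski1989,SpielmanTeng2014}, and coarse spaces built from the kernel of the energy in \cite{VMB1996}. Gluing polynomials along a dyadic stopping time is the technique of Whitney extension, cf.\ \cite{FeffermanKlartag2009}. We also use congestion--dilation estimates \cite{BomanHendrickson2003}, the sparse covers of \cite{AwerbuchPeleg1990}, and the combination of spanners with uniform sampling from \cite{KapralovPanigrahy2012,KoutisXu2016}.

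Section~\ref{sec:networks} introduces the energies \eqref{intro:energy}. The multilevel method is constructed and analyzed in Section~\ref{sec:multilevel}, and transferred to finite element problems in Section~\ref{sec:fem}. Section~\ref{sec:examples} treats the triharmonic equation, trusses, and discontinuous coefficients as examples.

\section{Networks of Polynomials}\label{sec:networks}
This section fixes the notation and describes the class of problems on which the solver operates.

\subsection{Notation}
Let $\mathbb P_k$ be the space of polynomials of degree at most $k$ on $\mathbb R^d$. We write $\alpha\lesssim\beta$ if $\alpha\le C\beta$, and $\alpha\eqsim\beta$ if $\alpha\lesssim\beta\lesssim\alpha$. In Sections~\ref{sec:networks} and~\ref{sec:multilevel}, constants depend only on $d$ and $m$. An operation is an exact arithmetic operation, a comparison, or the drawing of a random number.

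A symmetric matrix and its quadratic form are denoted by the same letter, and inequalities between matrices refer to their forms. If $\widetilde A$ is positive definite and $R$ is surjective, then $B=R\widetilde A^{-1}R^\intercal$ satisfies the auxiliary space identity (cf.\ \cite{Xu1996})
\begin{equation}\label{eq:aux}
B^{-1}(u)=\min\{\widetilde A(\tilde u):R\tilde u=u\}.
\end{equation}
A symmetric operator $Z$ is an \emph{approximate inverse} of a positive definite matrix $A$ if $\frac12A^{-1}\le Z\le\frac32A^{-1}$. Each step $u\leftarrow u+Z(f-Au)$ then reduces the energy norm of the error by at least one half. If $\alpha A^{-1}\le B\le\beta A^{-1}$ with known $\alpha,\beta>0$, then $O(\sqrt{\beta/\alpha})$ steps of the Chebyshev iteration with preconditioner $B$ define an approximate inverse of $A$; see, e.g., \cite{SpielmanTeng2014}.

\subsection{Scaled norms and multipliers}
We fix a space $\mathcal P$ of one of two types:
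\begin{enumerate}[(I)]
\item $\mathcal P=\mathbb P_{m-1}$ with $m\ge1$;
\item $\mathcal P$ is a linear space of affine vector fields on $\mathbb R^d$, in which case we put $m=2$.
\end{enumerate}
For $p\in\mathcal P$, $x\in\mathbb R^d$ and $\ell>0$, set
\[
\|p\|_{x,\ell}^2:=\sum_{j=0}^{m-1}\ell^{2(j-m+1)}|\nabla^jp(x)|^2.
\]
The definition and Taylor's formula give
\begin{align}
\|p\|_{x,\lambda}\le\|p\|_{x,\ell}&\le(\lambda/\ell)^{m-1}\|p\|_{x,\lambda}&&\text{if }\ell\le\lambda,\label{eq:scale}\\
\|p\|_{y,\ell}&\eqsim\|p\|_{x,\ell}&&\text{if }|x-y|\lesssim\ell.\label{eq:shift}
\end{align}

A function $\phi\in C^m(\mathbb R^d)$ is called \emph{$\ell$-smooth} if $|\nabla^j\phi|\lesssim\ell^{-j}$ for $0\le j\le m$. Define $M_x(\phi):\mathcal P\to\mathcal P$ as follows. For type (I), $M_x(\phi)p$ is the Taylor polynomial of degree $m-1$ of $\phi p$ at $x$. For type (II), $M_x(\phi)p:=\phi(x)p$. In both cases $M_x(\phi)$ is linear in $\phi$ and depends only on $\phi$ near $x$, and $M_x(1)$ is the identity.

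\begin{lemma}\label{lem:mult}
If $\phi$ is $\ell$-smooth and $|x-y|\le\lambda\le\ell$, then
\[
\|M_x(\phi)p\|_{x,\lambda}\lesssim\|p\|_{x,\lambda},\qquad
\|M_x(\phi)p-M_y(\phi)p\|_{x,\lambda}\lesssim\|p\|_{x,\ell},\qquad\forall\,p\in\mathcal P.
\]
\end{lemma}
\begin{proof}
The first estimate follows from the Leibniz rule. For type (I), the Leibniz rule and \eqref{eq:shift} also give $|\nabla^m(\phi p)|\lesssim\ell^{-1}\|p\|_{x,\ell}$ on the segment $[x,y]$. By Taylor's formula,
\[
|\nabla^j(M_x(\phi)p-M_y(\phi)p)(x)|\lesssim\lambda^{m-j}\ell^{-1}\|p\|_{x,\ell},\qquad 0\le j<m,
\]
and the second estimate follows. For type (II), combine $|\phi(x)-\phi(y)|\lesssim\lambda/\ell$ with $\|p\|_{x,\lambda}\le(\ell/\lambda)\|p\|_{x,\ell}$.
\end{proof}

\subsection{Networks and links}
A \emph{network} is a finite graph without loops or isolated vertices, possibly with multiple edges, together with the following data:
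\begin{itemize}
\item a position $x_a\in\mathbb R^d$ for each vertex $a$;
\item a length $\ell_e\ge\max\{1,|x_a-x_b|\}$ for each edge $e=ab$;
\item a set of \emph{pinned} vertices that meets every connected component.
\end{itemize}
Positions may coincide, and the degrees are not restricted. The \emph{spread} $\rho$ is the largest of all edge lengths and all distances between positions. Let $U$ be the space of families $u=(u_a)$ with $u_a\in\mathcal P$ and $u_a=0$ at the pinned vertices. After orienting the edges arbitrarily, we set
\[
A_e(u):=\|u_a-u_b\|_{x_a,\ell_e}^2\quad\text{for }e=ab,\qquad A(u):=\sum_eA_e(u).
\]
The form $A$ is positive definite on $U$.

We say that a path has \emph{width} $\lambda$ if the lengths of its edges and the distances between the positions of its vertices are at most $\lambda$. A \emph{link} $\gamma$ is a path with ends $a\ne b$ and a specified width $\lambda$. Its energy is $A_\gamma(u):=\|u_a-u_b\|_{x_a,\lambda}^2$. For a family $\mathcal L$ of links, with repetitions allowed, put $A_{\mathcal L}:=\sum_{\gamma\in\mathcal L}A_\gamma$. The \emph{dilation} of $\mathcal L$ is the largest number $|\gamma|$ of edges in one of its links. The \emph{congestion} is the largest number of its links that contain a given edge. A walk will always be shortened to a path by deleting its cycles, which increases none of these quantities.

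\begin{lemma}\label{lem:path}
Every link satisfies $A_\gamma\lesssim|\gamma|\sum_{e\in\gamma}A_e$. Hence a family with dilation $D$ and congestion $c$ satisfies $A_{\mathcal L}\lesssim cD\,A$.
\end{lemma}
\begin{proof}
For an edge $e=a'b'$ of $\gamma$, \eqref{eq:scale} and \eqref{eq:shift} give $\|u_{a'}-u_{b'}\|^2_{x_a,\lambda}\lesssim A_e(u)$. Sum the differences along $\gamma$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Multilevel Method for Networks}\label{sec:multilevel}
We first construct a two-level preconditioner whose coarse problem is again a network, and then apply it recursively. Fix a network with $N$ edges and spread $\rho$, a number $\Lambda\ge\max\{2,\log(N\rho)\}$, and an integer $K$ with $2\le K\le N$. We write $\alpha\lessapprox\beta$ if $\alpha\le C\Lambda^C\beta$. These factors do not depend on $K$.

\subsection{Partition of unity}
Let $\psi\in C^m(\mathbb R^d)$ be a nonnegative tensor product B-spline whose integer translates sum to one, supported in the ball $|x|\le c_0$. A \emph{scale} is one of the numbers $\frac12,1,2,4,\dots,\ell_*$, where $\ell_*$ is the least power of two with $\ell_*\ge\rho$. For a scale $\ell$ and $z\in\ell\mathbb Z^d$, put $\psi_{\ell,z}(x):=\psi((x-z)/\ell)$.

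Consider the subgraph formed by the vertices with $|x_a-z|\le(c_0+1)\ell$ and the edges of length at most $\ell$ between them. Its connected components $\omega$ are the \emph{patches} of $(\ell,z)$, and we write $\ell_\omega:=\ell$ and $\psi_\omega:=\psi_{\ell,z}$. Patches of different pairs $(\ell,z)$ are regarded as different. The definition has the following consequence.
\begin{itemize}
\item[($*$)] If $x\in\supp\psi_{\ell,z}$, then every connected subgraph with edge lengths at most $\ell$ and positions within distance $\ell$ of $x$ is contained in one patch of $(\ell,z)$.
\end{itemize}
Let $\vol\omega:=\sum_{a\in\omega}\deg a$, with degrees taken in the whole network. A vertex lies in $\lesssim1$ patches of each scale, and there are $\lesssim\Lambda$ scales. Thus
\begin{equation}\label{eq:overlap}
\#\{\omega:a\in\omega\}\lessapprox1,\qquad\sum_\omega\vol\omega\lessapprox N.
\end{equation}
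A patch is \emph{small} if $\vol\omega\le K$ or $\ell_\omega=\frac12$, and \emph{large} otherwise. Patches of scale $\frac12$ are single vertices, so every small patch has at most $K$ vertices.

For a vertex $a$, let $\chi_{\ell,a}$ be the sum of $\psi_\omega$ over the small patches $\omega\ni a$ of scale $\ell$. For a small patch $\omega$, define
\[
\phi_{\omega,a}:=\psi_\omega\prod_{\ell>\ell_\omega}(1-\chi_{\ell,a})\ \text{ if }a\in\omega,\qquad
\phi_{\omega,a}:=0\ \text{ if }a\notin\omega,
\]
and $M_{\omega,a}:=M_{x_a}(\phi_{\omega,a})$. We call $\omega$ \emph{active at $a$} if $M_{\omega,a}\ne0$, and denote by $\mathcal W$ the set of small patches that are active at some vertex.

\begin{lemma}\label{lem:pu}
Let $\omega$ be a small patch and $e=ab$ an edge.
\begin{enumerate}[\rm(i)]
\item The function $\phi_{\omega,a}$ is $\ell_\omega$-smooth, and $\sum_{\omega'\in\mathcal W}M_{\omega',a}$ is the identity.
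\item If $\ell_e\le\ell_\omega$, then $\phi_{\omega,a}=\phi_{\omega,b}$ near $[x_a,x_b]$. Both vanish there unless $e\in\omega$.
\item If $\omega$ is active at $a$, then either $\ell_\omega=\ell_*$ and $\omega$ contains a pinned vertex, or $a$ lies in a large patch of scale $2\ell_\omega$.
\item If $\omega$ is active at $a$ and $\ell_\omega<\ell_e$, then every patch active at $a$ or $b$ has scale $\lesssim\ell_e$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The factor of scale $\ell$ in $\phi_{\omega,a}$ has values in $[0,1]$, and its partial derivatives of order $j\le m$ are bounded by $(C/\ell)^j$. The Leibniz rule bounds those of the product by $(\sum_{\ell\ge\ell_\omega}C/\ell)^j\lesssim\ell_\omega^{-j}$. For each scale, the functions $\psi_{\omega'}$ with $\omega'\ni a$ sum to one near $x_a$. In particular $\chi_{1/2,a}=1$ near $x_a$, and there
\[
\sum_{\omega'\text{ small}}\phi_{\omega',a}=\sum_\ell\chi_{\ell,a}\prod_{\ell'>\ell}(1-\chi_{\ell',a})=1-\prod_\ell(1-\chi_{\ell,a})=1.
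\]

(ii) Let $\ell\ge\ell_e$. By ($*$), either $\psi_{\ell,z}$ vanishes near $[x_a,x_b]$, or $e$ lies in one patch of $(\ell,z)$. Hence $\chi_{\ell,a}=\chi_{\ell,b}$ near the segment. The same alternative, applied to $\psi_\omega$, gives the claim.

(iii) We have $a\in\omega$ and $x_a\in\supp\psi_\omega$. If $\ell_\omega=\ell_*$, then ($*$) shows that $\omega$ is a whole component of the network. Otherwise $\chi_{2\ell_\omega,a}$ is not identically one near $x_a$, so some patch of scale $2\ell_\omega$ containing $a$ is large.

(iv) Since $\ell_\omega<\ell_*$, part (iii) provides a large patch $\omega^+\ni a$ of scale less than $2\ell_e$. The connected graph $\omega^+\cup e$ has edge lengths and Euclidean diameter at most $C\ell_e$, with $C\geq2$. By ($*$), a patch of scale at least $C\ell_e$ that is active at $a$ or $b$ would contain $\omega^+$. It could then not be small.
\end{proof}

\subsection{Interpolation operator}
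The set $\mathcal W$ may have far more than $N/K$ members, because the volume can jump from one scale to the next. We therefore let several patches share one coarse unknown.

\begin{lemma}\label{lem:roots}
One can assign to each $\omega\in\mathcal W$ a vertex $r_\omega$, its root, and to each $a\in\omega$ a possibly trivial path $\gamma_{a,\omega}$ from $a$ to $r_\omega$, such that:
\begin{enumerate}[\rm(i)]
\item $r_\omega$ is pinned whenever $\omega$ contains a pinned vertex, and the set $\mathcal R$ of unpinned roots has $\lessapprox N/K$ elements;
\item $\gamma_{a,\omega}$ has at most $2K$ edges and width $C\ell_\omega$;
\item for every edge $e$, the sum of $\deg a$ over the pairs $(a,\omega)$ with $e\in\gamma_{a,\omega}$ is $\lessapprox K$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\omega$ contains a pinned vertex, take it as the root and choose the paths inside $\omega$. Otherwise, choose a vertex $c_\omega$ at which $\omega$ is active. By Lemma~\ref{lem:pu}(iii), we can assign $\omega$ to a large patch of scale $2\ell_\omega$ containing $c_\omega$.

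Fix a large patch $\omega^+$ and a depth-first tour of one of its spanning trees. The tour traverses each tree edge twice. List its steps in order, each with weight one. Insert every patch $\omega$ assigned to $\omega^+$ into this list, with weight $\vol\omega$, at the first visit to $c_\omega$. Let $t_\omega$ be the total weight preceding $\omega$, and group the patches by the value of $\lfloor t_\omega/K\rfloor$. All members of a group receive the root $c_{\omega'}$, where $\omega'$ is the last member. The path $\gamma_{a,\omega}$ runs inside $\omega$ from $a$ to $c_\omega$, and then follows the tour to the root.

Since $\vol\omega^+>K$, the number of groups in $\omega^+$ is at most
\[
\frac1K\Big(3\vol\omega^++\sum_{\omega\text{ assigned to }\omega^+}\vol\omega\Big),
\]
and (i) follows from \eqref{eq:overlap}. The part of the tour used by one group has fewer than $K$ steps, which gives (ii). Different groups use different steps, and the members of a group other than the last have total volume less than $K$. Thus a large patch containing $e$ contributes at most $2K$ to the sum in (iii). The parts of the paths inside a small patch containing $e$ contribute at most its volume, which is at most $K$. Now (iii) follows from \eqref{eq:overlap}.
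\end{proof}

Define the interpolation operator $P:U\to U$ by
\[
(Pu)_a:=\sum_{\omega\in\mathcal W}M_{\omega,a}\,u_{r_\omega}.
\]
By Lemma~\ref{lem:roots}(i), $Pu$ vanishes at the pinned vertices. Let $U_\omega\subset U$ be the subspace of families that vanish outside $\omega$.

\begin{lemma}\label{lem:decomp}
For every $u\in U$ there are $u^\omega\in U_\omega$ such that
\[
u=Pu+\sum_{\omega\in\mathcal W}u^\omega,\qquad\sum_{\omega\in\mathcal W}A(u^\omega)\lessapprox K^2A(u).
\]
\end{lemma}
\begin{proof}
Put $u^\omega_a:=M_{\omega,a}(u_a-u_{r_\omega})$. Then $u^\omega\in U_\omega$, and the decomposition holds by Lemma~\ref{lem:pu}(i). For an edge $e=ab$ with $\ell_e\le\ell_\omega$, write
\[
u^\omega_a-u^\omega_b=(M_{\omega,a}-M_{\omega,b})(u_a-u_{r_\omega})+M_{\omega,b}(u_a-u_b)
\]
and apply Lemmas~\ref{lem:pu}(ii) and~\ref{lem:mult}. If $\ell_e>\ell_\omega$, estimate the two ends separately, using
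\[
\|u_a^\omega\|_{x_a,\ell_e}\le\|u_a^\omega\|_{x_a,\ell_\omega}\lesssim\|u_a-u_{r_\omega}\|_{x_a,\ell_\omega}.
\]
Together these give
\[
A(u^\omega)\lesssim\sum_{e\in\omega}A_e(u)+\sum_{a\in\omega}\deg a\,\|u_a-u_{r_\omega}\|^2_{x_a,\ell_\omega}.
\]
By Lemmas~\ref{lem:path} and~\ref{lem:roots}(ii), the last squared norm is $\lesssim K\sum_{e\in\gamma_{a,\omega}}A_e(u)$. Sum over $\omega$, and use \eqref{eq:overlap} and Lemma~\ref{lem:roots}(iii).
\end{proof}

\begin{lemma}\label{lem:links}
There is a family $\mathcal L$ of $\lessapprox N$ links between roots, with dilation $\lesssim K$ and congestion $\lessapprox K$, such that
\[
A(Pu)\lessapprox A_{\mathcal L}(u),\qquad\forall\,u\in U.
\]
The widths of these links are powers of two between $1$ and $C\rho$.
\end{lemma}
\begin{proof}
Take an edge $e$, two of its ends $c,c'$, possibly equal, a patch $\omega$ active at $c$, and a patch $\omega'$ active at $c'$. If $r_\omega\ne r_{\omega'}$, join these roots by $\gamma_{c,\omega}$ and $\gamma_{c',\omega'}$, together with $e$ when $c\ne c'$. Set
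\[
\sigma:=\max\{\ell_\omega,\ell_{\omega'}\}\ \text{ if }c=c',\qquad
\sigma:=\max\{\ell_\omega,\ell_{\omega'},\ell_e\}\ \text{ if }c\ne c'.
\]
We can take a power of two comparable to $\sigma$ as the width of this link. Its energy is then comparable to $\|p_\omega-p_{\omega'}\|^2_{x_c,\sigma}$, where $p_\omega:=u_{r_\omega}$. Let $\mathcal L$ consist of all links so obtained. Each edge produces $\lessapprox1$ links, and each $\gamma_{a,\omega}$ is used $\lessapprox\deg a$ times. The bounds on the size, dilation and congestion follow from Lemma~\ref{lem:roots}.

It remains to bound $A_e(Pu)$ by the links produced by $e=ab$. Suppose first that all patches active at $a$ or $b$ have scale at least $\ell_e$, and let $\omega_0$ be one of least scale. By Lemma~\ref{lem:pu}(i),
\[
(Pu)_a-(Pu)_b=\sum_\omega(M_{\omega,a}-M_{\omega,b})(p_\omega-p_{\omega_0}),
\]
where the sum runs over these $\lessapprox1$ patches. By Lemmas~\ref{lem:pu}(ii) and~\ref{lem:mult}, the $\|\cdot\|_{x_a,\ell_e}$ norm of a term is $\lesssim\|p_\omega-p_{\omega_0}\|_{x_a,\ell_\omega}$. This vanishes or is controlled by a link with $\sigma=\ell_\omega$.

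In the remaining case, all patches active at $a$ or $b$ have scale $\lesssim\ell_e$, by Lemma~\ref{lem:pu}(iv). For $c\in\{a,b\}$, let $\omega_c$ have least scale among the patches active at $c$. Then \eqref{eq:scale} and Lemma~\ref{lem:mult} give
\[
\|(Pu)_c-p_{\omega_c}\|_{x_c,\ell_e}\lesssim\sum_{\omega\text{ active at }c}\|p_\omega-p_{\omega_c}\|_{x_c,\ell_\omega}.
\]
These terms are controlled by links with $c=c'$ and $\sigma=\ell_\omega$. Finally, $\|p_{\omega_a}-p_{\omega_b}\|_{x_a,\ell_e}$ is controlled by a link through $e$, for which $\sigma\eqsim\ell_e$.
\end{proof}

\subsection{Coarse network}
The family $\mathcal L$ has few unpinned ends but too many links. To reduce it we use the matrix Chernoff inequality \cite[Theorem~1.1]{Tropp2012} in the following form. Let $Y_i$ be independent positive semidefinite random matrices of order $n$, let $H=\sum_i\mathbb EY_i$, and suppose that $Y_i\le H/t$ almost surely. Then
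\begin{equation}\label{eq:chernoff}
\sum_iY_i\ge\tfrac12H\quad\text{with probability at least }1-ne^{-t/8}.
\end{equation}
For singular $H$ this follows by passing to the quotient by $\ker H$.

\begin{lemma}\label{lem:sparse}
With probability at least $1-e^{-2\Lambda}$, one can construct in $\lessapprox NK$ operations a family $\mathcal L_c$ of $\lessapprox N/K$ links, with dilation $\lessapprox K$, congestion $\lessapprox1$ and widths $\lessapprox\rho$, such that $A_{\mathcal L}\le2KA_{\mathcal L_c}$ on $U$.
\end{lemma}
\begin{proof}
\emph{Step 1: clusters.} We treat the links of each width $\lambda$ separately, in rounds. In a round, pick an available link $\gamma$ and put $\mathcal C_0:=\{\gamma\}$. Let $\mathcal C_{i+1}$ consist of the available links that share a vertex with a member of $\mathcal C_i$. Stop at the first $i$ with $|\mathcal C_{i+1}|\le2|\mathcal C_i|$, so that $i\le\log_2|\mathcal L|\lesssim\Lambda$. The union of the links in $\mathcal C_i$ is a \emph{cluster}. The links in $\mathcal C_{i+1}\setminus\mathcal C_i$ are postponed to the next round, and all of $\mathcal C_{i+1}$ becomes unavailable in this one. Repeat until no link is available.

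The clusters of one round are vertex-disjoint, and at most half of the links are postponed. There are thus $\lesssim\Lambda$ rounds for each of the $\lesssim\Lambda$ widths, and every vertex lies in $\lessapprox1$ clusters. A cluster has a breadth-first spanning tree of depth $\lesssim\Lambda K$, and all its positions lie within distance $\lambda':=C\Lambda\lambda$ of one another.

\emph{Step 2: shortcuts.} The \emph{terminals} of a cluster are its vertices in $\mathcal R$, together with one pinned vertex if it contains any. Number them $b_0,b_1,\dots$ in the order of their first visits by a depth-first tour of the tree. For $i\ge1$, let $2^j$ be the largest power of two dividing $i$. Join $b_{i-2^j}$ to $b_i$ by the tree path, with width $\lambda'$. Let $\mathcal S$ be the family of these links, over all clusters.

A cluster contributes at most as many links as it has vertices in $\mathcal R$, so $|\mathcal S|\lessapprox N/K$. The dilation is $\lessapprox K$. For fixed $j$, the intervals $[i-2^j,i]$ do not overlap, and each tree path uses only edges from the corresponding part of the tour. Hence each tree edge is used at most twice for each $j$, and $\mathcal S$ has congestion $\lessapprox1$.

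Every terminal is joined to $b_0$ by a chain of $\lesssim\Lambda$ shortcuts. Each end of a link $\gamma\in\mathcal L$ is either a terminal of the cluster of $\gamma$, or is pinned and so carries the same value as the pinned terminal. Summing along two chains, and using \eqref{eq:scale}--\eqref{eq:shift} with $\lambda'/\lambda\lesssim\Lambda$, we obtain
\begin{equation}\label{eq:stretch}
A_\gamma\le\tau A_{\mathcal S}\quad\text{on }U,\qquad\forall\,\gamma\in\mathcal L,
\end{equation}
where $1\le\tau\lessapprox1$.

\emph{Step 3: sampling.} Let $t:=\lceil C_1\Lambda\rceil$ with a large constant $C_1$, and let $q:=\tau t/K$. If $q\ge1$, then $K\lessapprox1$ and we take $\mathcal L_c:=\mathcal L$. Otherwise select each $\gamma\in\mathcal L$ independently with probability $q$, with indicator $\xi_\gamma$. Let $\mathcal L_c$ consist of $\mathcal S$ and the selected links. The form
\[
Y:=A_{\mathcal S}+\frac1{\tau t}\sum_{\gamma\in\mathcal L}\xi_\gamma A_\gamma
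\]
has expectation $H=A_{\mathcal S}+K^{-1}A_{\mathcal L}$. Split $A_{\mathcal S}$ into $t$ equal deterministic summands. By \eqref{eq:stretch}, every summand of $Y$ is then at most $H/t$. Therefore \eqref{eq:chernoff} gives
\[
K^{-1}A_{\mathcal L}\le H\le2Y\le2A_{\mathcal L_c},
\]
except with probability $\lesssim Ne^{-t/8}$.

A sum of independent indicators with mean $\nu$ exceeds $6\nu+t$ with probability at most $2^{-t}$. The number of selected links has mean $\lessapprox N/K$, and the number through a given edge has mean $\lessapprox qK\lessapprox1$. Since $N\le e^\Lambda$, a union bound finishes the proof if $C_1$ is large. For the cost, note that each round scans each link and each list of links at a vertex a bounded number of times, and that the links have $\lessapprox NK$ edges in total.
\end{proof}

The \emph{coarse network} has the ends of the links of $\mathcal L_c$ as its vertices, with their old positions. Each link becomes an edge whose length is the width of the link. Pinned vertices remain pinned, and we pin one further vertex in every component that has none. Denote its space and its form by $U_c$ and $A_c$. Extension by zero identifies $U_c$ with a subspace of $U$, on which $A_c=A_{\mathcal L_c}$.

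Let $P_c$ be the restriction of $P$ to $U_c$. Let $I_\omega:U_\omega\to U$ be the inclusion, and put $A_\omega:=I_\omega^\intercal AI_\omega$. The two-level preconditioner is
\begin{equation}\label{eq:twolevel}
B:=\sum_{\omega\in\mathcal W}I_\omega A_\omega^{-1}I_\omega^\intercal+K^{-1}P_cA_c^{-1}P_c^\intercal.
\end{equation}

\begin{theorem}\label{thm:twolevel}
With probability at least $1-e^{-2\Lambda}$, the coarse network has $\lessapprox N/K$ edges and spread $\lessapprox\rho$, and
\begin{equation}\label{eq:cond}
A\lessapprox B^{-1}\lessapprox K^2A.
\end{equation}
Apart from the coarse solve, $B$ is constructed in $\lessapprox NK^2$ operations and applied in $\lessapprox NK$ operations.
\end{theorem}
\begin{proof}
Lemmas~\ref{lem:links}, \ref{lem:sparse} and~\ref{lem:path} give
\begin{equation}\label{eq:chain}
A(Pu)\lessapprox KA_{\mathcal L_c}(u)\lessapprox K^2A(u),\qquad\forall\,u\in U.
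\end{equation}
Each edge meets $\lessapprox1$ patches. Hence, for arbitrary $u^\omega\in U_\omega$ and $u_c\in U_c$,
\[
A\Big(\sum_\omega u^\omega+Pu_c\Big)\lessapprox\sum_\omega A(u^\omega)+KA_c(u_c).
\]
Conversely, let $u\in U$. Restrict $u$ to the coarse vertices, and on each component with a newly pinned vertex subtract the value at that vertex. This gives $u_c\in U_c$ with $A_{\mathcal L_c}(u-u_c)=0$. By \eqref{eq:chain}, $Pu_c=Pu$ and $KA_c(u_c)\lessapprox K^2A(u)$. Together with Lemma~\ref{lem:decomp} and the identity \eqref{eq:aux}, this proves \eqref{eq:cond}.

The patches, the matrices $M_{\omega,a}$ and the roots are found in $\lessapprox N$ operations by sorting and graph search. Listing $\mathcal L$ and constructing $\mathcal L_c$ take $\lessapprox NK$ operations. Finally, $\dim U_\omega\lesssim K$ and $\sum_\omega\dim U_\omega\lessapprox N$. So the matrices $A_\omega$ are inverted in $\lessapprox NK^2$ operations, and their inverses are applied in $\lessapprox NK$ operations.
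\end{proof}

\subsection{Complexity analysis}
\begin{theorem}\label{thm:network}
Consider a network with $N$ edges and spread $\rho$, and let $L:=\log(16N\rho)$. With probability at least $1-e^{-L}$, an approximate inverse of $A$ can be constructed, and applied to any vector, in $N\exp(C\sqrt{L\log L})$ operations.
\end{theorem}
\begin{proof}
Take $\Lambda:=C_0L$ with a large constant $C_0\geq2$, and put $\beta:=\sqrt{\Lambda\log\Lambda}$. Let $\Theta=C\Lambda^C\geq2$ bound all factors hidden in Theorem~\ref{thm:twolevel}, and choose $K:=\lceil\Theta e^\beta\rceil$. Starting from the given network, apply that theorem repeatedly, and stop at the first level $J$ with fewer than $K$ edges. The numbers of edges and the spreads satisfy
\[
N_{j+1}\le\Theta N_j/K\le e^{-\beta}N_j,\qquad\rho_{j+1}\le\Theta\rho_j.
\]
Hence $J\le\Lambda/\beta$ and $J\log\Theta\lesssim\beta$. For large $C_0$ we get inductively $\log(N_j\rho_j)\le L+C\beta\le\Lambda$, so the same $\Lambda$ is admissible on every level. The probability of failure is at most $Je^{-2\Lambda}\le e^{-L}$.

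Let $A_j$ be the form on level $j$, and put $Z_J:=A_J^{-1}$. Given an approximate inverse $Z_{j+1}$ of $A_{j+1}$, use it in place of $A_c^{-1}$ in \eqref{eq:twolevel}. This changes the bounds in \eqref{eq:cond} by at most a factor of two. Thus $\lessapprox K$ Chebyshev steps define an approximate inverse $Z_j$ of $A_j$. The cost $T_j$ of applying $Z_j$ satisfies
\[
T_j\le\Theta_1K(KN_j+T_{j+1}),\qquad T_J\le\Theta_1KN_J,
\]
with $1\le\Theta_1\lessapprox1$. Since $K^jN_j\le\Theta^jN$, we conclude that
\begin{equation}\label{eq:recursion}
T_0\le\sum_{j=0}^J(\Theta_1K)^j\,\Theta_1K^2N_j\le(J+1)(\Theta\Theta_1)^{J+1}K^2N\le Ne^{C\beta}.
\end{equation}
The setup costs $\lessapprox NK^2$ operations, and $\beta\lesssim\sqrt{L\log L}$.
\end{proof}

\subsection{Networks with arbitrary weights}
For $m=2$ we can also treat the forms $A=\sum_e\alpha_eA_e$ with arbitrary $\alpha_e>0$, provided that all edges have the same length. Here we use approximate Gaussian elimination \cite{KyngSachdeva2016} in the partial form proved in \cite{DKPRS2017}, which reads as follows.

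Let $G$ be the Laplacian of a connected graph with $n\le e^\Lambda$ positively weighted edges, and let $S$ be a nonempty set of vertices. With probability at least $1-e^{-4\Lambda}$, one computes in $\lessapprox n$ operations the Laplacian $G_S$ of a weighted graph on $S$ with $\lessapprox|S|$ edges, a positive diagonal matrix $D$, and a matrix $R$ with $\lessapprox n$ nonzero entries, such that
\begin{equation}\label{eq:cholesky}
\tfrac12G(y)\le D(Ry)+G_S(y|_S)\le2G(y),\qquad\forall\,y.
\end{equation}
The map $y\mapsto(Ry,y|_S)$ is invertible, and triangular in the order of elimination.

\begin{theorem}\label{thm:weighted}
Let $m=2$, and consider a network with $N$ edges of a common length $\ell$. Then Theorem~\ref{thm:network} holds for $A=\sum_e\alpha_eA_e$, with $L=\log(16N)$ and with $C$ independent of the weights.
\end{theorem}
\begin{proof}
Take $\Lambda:=L$. Partition $\mathbb R^d$ into half-open cubes of side $K\ell$, and consider the shifts of this partition by $i\ell(1,\dots,1)$, $0\le i<K$. An edge is \emph{cut} if its ends lie in different cubes. Each edge is cut for at most $d$ shifts, so we can choose a shift with at most $dN/K$ cut edges.

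Put $\ell':=\sqrt dK\ell$. On each uncut edge in the cube with center $z$, replace the norm by $\|\cdot\|_{z,\ell'}$. On each cut edge, replace $\ell$ by $\ell'$. By \eqref{eq:scale}--\eqref{eq:shift} with $m=2$, the new form $A'$ satisfies $A'\lesssim A\lesssim K^2A'$.

Merge the pinned vertices within each cube. On a connected component of the uncut edges, $A'$ is the tensor product of a scalar Laplacian $G$ with the single form $\|\cdot\|^2_{z,\ell'}$. Let $S$ consist of the ends of cut edges in this component and of its pinned vertex, if it has one. This set is nonempty, since every component of the network contains a pinned vertex. The inequalities \eqref{eq:cholesky} are preserved by the tensor product.

After a sparse triangular change of variables, $A'$ is therefore equivalent to the direct sum of a block diagonal form and a positive definite form $A_c$. The latter consists of the cut edges and the edges of the graphs $G_S$. By \eqref{eq:shift}, we may take it to be the form of a weighted network with common length $\ell'$. It has $\lessapprox N/K$ edges, because a component that meets no cut edge has $|S|=1$ and contributes none.

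We have obtained a preconditioner with condition number $\lesssim K^2$, whose application takes $\lessapprox N$ operations and one solve with $A_c$. The choice of $K$ and the recursion \eqref{eq:recursion} now apply as before. There are at most $2N$ eliminations on each of at most $\Lambda$ levels, so the probability of failure is at most $e^{-L}$.
\end{proof}

\section{Fast Solvers for Polyharmonic Equations and Linear Elasticity}\label{sec:fem}
We now reduce \eqref{intro:problem} to a network by estimates that involve only neighboring elements. From here on, $N$ is the number of elements. Constants may also depend on the polynomial degree, on the shape regularity, and on the constants in the stated hypotheses. They do not otherwise depend on $\Omega$ or $\Gamma$.

\subsection{Discrete problems}
We consider a differential operator $\mathcal D$ of order $s$ with kernel $\mathcal P$, from the following list:
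\[
\begin{array}{c|ccc}
\mathcal D&s&\mathcal P&\theta\\ \hline
\nabla^m&m&\mathbb P_{m-1}&d-2\\
\sym\grad&1&\text{rigid motions}&d\\
\dev\grad&1&\{cx+b:c\in\mathbb R,\ b\in\mathbb R^d\}&d
\end{array}
\]
Here $\sym$ and $\dev$ denote the symmetric and the traceless part. The last two kernels are of type (II), so that $\theta=d+2(m-1)-2s$ in every row.

Let $\mathbb P_k(\mathcal T_h)$, $k\ge s$, be the space of discontinuous piecewise polynomials, scalar or vector-valued as appropriate. Let $\mathcal F$ consist of the interior faces and the faces in $\Gamma$. We denote by $h_T$ and $h_F$ the diameters, by $\|\cdot\|_T$ and $\|\cdot\|_F$ the $L^2$ norms, and by $[\cdot]$ the jump, which is the trace on $\Gamma$. Define
\begin{equation}\label{eq:broken}
\tn{v}^2:=\sum_{T\in\mathcal T_h}\|\mathcal Dv\|_T^2+\sum_{F\in\mathcal F}\sum_{j=0}^{s-1}h_F^{2(j-s)+1}\|[\nabla^jv]\|_F^2.
\end{equation}
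For $\mathcal D=\dev\grad$ and $\Gamma=\partial\Omega$, this is the quantity in the broken Korn-type inequality of \cite{GuHuang2025}. We assume the following about the space $V_h\subset\mathbb P_k(\mathcal T_h)$ and the form $a_h$.
\begin{enumerate}
\item[(H1)] The form $a_h$ is symmetric, is given by a matrix with $\lesssim N$ nonzero entries, and satisfies $a_h(v,v)\eqsim\tn{v}^2$ on $V_h$.
\item[(H2)] A projection $E_h$ of $\mathbb P_k(\mathcal T_h)$ onto $V_h$ is given by a matrix with $\lesssim N$ nonzero entries, and satisfies $\tn{E_hv}\lesssim\tn{v}$.
\end{enumerate}
If $\Gamma=\emptyset$, we assume that $\mathcal P\subset V_h$ and that $f$ vanishes on $\mathcal P$, and we pose \eqref{intro:problem} in $V_h/\mathcal P$.

\subsection{Reduction to a network}
Rescale so that $\min_Th_T=1$, and let $\mu:=\max_Th_T/\min_Th_T$. Take one vertex for each element $T$, placed at its barycenter $x_T$. An interior face $F=T\cap T'$ gives an edge of length $h_T+h_{T'}$. A face $F\subset\Gamma$ of $T$ gives an edge of length $h_T$ to a new pinned vertex, also placed at $x_T$. If $\Gamma=\emptyset$, we pin the vertex of one element instead. Since $\Omega$ is connected, this is a connected network with at most $(d+1)N$ edges and spread $\lesssim N\mu$. Let $\Pi$ be the elementwise $L^2$ projection onto $\mathcal P$.

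\begin{lemma}\label{lem:split}
For all $v\in\mathbb P_k(\mathcal T_h)$,
\[
\tn{v}^2\eqsim\sum_{T\in\mathcal T_h}h_T^{-2s}\|v-\Pi v\|_T^2+\sum_{F\in\mathcal F}h_F^\theta A_F(\Pi v).
\]
\end{lemma}
\begin{proof}
The space $\mathcal P$ is invariant under translations and dilations. Scaling and the equivalence of norms in finite dimensions give, for a face $F$ of $T$,
\begin{equation}\label{eq:local}
\|\mathcal Dv\|_T\eqsim h_T^{-s}\|v-\Pi v\|_T,\qquad
\sum_{j<s}h_F^{2(j-s)+1}\|\nabla^j(v|_T)\|_F^2\lesssim h_T^{-2s}\|v\|_T^2.
\end{equation}
No nonzero $p\in\mathcal P$ vanishes on a hyperplane together with its derivatives of order less than $s$. For the two affine kernels, this holds because neither a skew-symmetric matrix nor a multiple of the identity has rank one. By scaling and compactness of the set of element shapes,
\[
\sum_{j<s}h_F^{2(j-s)+1}\|\nabla^jp\|_F^2\eqsim h_T^{-2s}\|p\|_T^2\eqsim h_F^\theta\|p\|^2_{x_T,h_T},\qquad\forall\,p\in\mathcal P.
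\]
Apply this to the jumps of $\Pi v$. By \eqref{eq:local}, the jumps of $v-\Pi v$ on $F$ are bounded by $\|\mathcal Dv\|_T$ on the adjacent elements. The triangle inequality gives both directions of the claim.
\end{proof}

The usual averaging argument, cf.\ \cite{Brenner2004}, verifies (H2) for finite element spaces.

\begin{lemma}\label{lem:average}
Let $V_h$ be defined by the shape function space $\mathbb P_k$ and by single-valued degrees of freedom $\chi$ attached to subsimplices, some of those on $\Gamma$ being set to zero. Assume that they can be normalized so that $\|q\|_T^2\eqsim h_T^d\sum_{\chi\text{ on }T}|\chi(q)|^2$ for $q\in\mathbb P_k$. Assume also that the elements around each subsimplex carrying a degree of freedom are connected through faces containing that subsimplex. Then {\rm(H2)} holds.
\end{lemma}
\begin{proof}
Define $E_hv$ by averaging each free degree of freedom over the elements that share it. Let $v_T$ be the polynomial $v|_T$. Let $\eta_F^2$ be the sum of the terms of \eqref{eq:broken} that belong to $F$ and to its adjacent elements. The proof of Lemma~\ref{lem:split} shows that $\|v_T-v_{T'}\|_T\lesssim h_F^s\eta_F$ for $F=T\cap T'$, and $\|v_T\|_T\lesssim h_F^s\eta_F$ for a face $F\subset\Gamma$ of $T$.

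The elements sharing a degree of freedom are bounded in number and comparable in size. Summing these estimates along chains of such elements gives
\[
\sum_Th_T^{-2s}\|v-E_hv\|_T^2\lesssim\tn{v}^2.
\]
By \eqref{eq:local}, the left side bounds $\tn{v-E_hv}^2$ up to a constant.
\end{proof}

The connectivity assumption holds whenever $\overline\Omega$ is a manifold with boundary, in particular for every Lipschitz polyhedron.

\subsection{Complexity of the solver}
\begin{theorem}\label{thm:main}
Assume {\rm(H1)} and {\rm(H2)}. Let $0<\varepsilon\le\frac12$ and $L:=\log(16N\mu)$. With probability at least $1-1/N$, one can compute $\tilde u_h\in V_h$ with
\[
a_h(u_h-\tilde u_h,u_h-\tilde u_h)\le\varepsilon^2a_h(u_h,u_h)
\]
in at most
\[
\mu^{\theta/2}\,N\exp\big(C\sqrt{L\log L}\,\big)\log(1/\varepsilon)
\]
operations, where $C$ is independent of $\Omega$ and $\Gamma$. In particular, the bound \eqref{intro:cost} holds on quasi-uniform meshes. For $\mathcal D=\nabla^m$ and $d=2$, it holds whenever $\mu$ is bounded by a fixed power of $N$.
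\end{theorem}
\begin{proof}
Identify $U$ with a space of piecewise polynomials. On $\ker\Pi\times U$, define
\[
\widetilde A(w,u):=\sum_Th_T^{-2s}\|w\|_T^2+A(u),\qquad R(w,u):=E_h(w+u).
\]
Since $1\lesssim h_F^\theta\le\mu^\theta$, Lemma~\ref{lem:split} and the hypotheses give
\[
a_h(R(w,u),R(w,u))\lesssim\mu^\theta\widetilde A(w,u).
\]
Conversely, every $v\in V_h$ equals $R(v-\Pi v,\Pi v)$, and $\widetilde A(v-\Pi v,\Pi v)\lesssim a_h(v,v)$. If $\Gamma=\emptyset$, we use here the representative of $v$ for which $\Pi v$ vanishes on the pinned element.

By \eqref{eq:aux}, $R\widetilde A^{-1}R^\intercal$ is a preconditioner for $a_h$ with condition number $\lesssim\mu^\theta$. The first part of $\widetilde A$ is block diagonal. For the second, replace $A^{-1}$ by the approximate inverse of Theorem~\ref{thm:network}. Then $\lesssim\mu^{\theta/2}$ Chebyshev steps give an approximate inverse for $a_h$, and $\lceil\log_2(1/\varepsilon)\rceil$ iterations with it give $\tilde u_h$.
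\end{proof}

Next, let a number $\alpha_T>0$ be given on each element. Let $\alpha_F$ be the least value of $\alpha_T$ on the elements adjacent to $F$. The \emph{weighted norm} is obtained by multiplying the terms of \eqref{eq:broken} by $\alpha_T$ and $\alpha_F$, respectively.

\begin{theorem}\label{thm:contrast}
Let $\mathcal D$ be $\nabla^2$, $\sym\grad$ or $\dev\grad$, and let $\mathcal T_h$ be quasi-uniform. If {\rm(H1)} and {\rm(H2)} hold for the weighted norm, then the conclusion of Theorem~\ref{thm:main} holds with the cost \eqref{intro:cost}, and $C$ is independent of $\Omega$, $\Gamma$ and the numbers $\alpha_T$.
\end{theorem}
\begin{proof}
Since $\alpha_F\le\alpha_T$ for $F\subset T$, the proof of Lemma~\ref{lem:split} remains valid with the weights inserted. By quasi-uniformity and \eqref{eq:scale}, we may give all edges the common length $2\max_Th_T$. Repeat the preceding proof with Theorem~\ref{thm:weighted} in place of Theorem~\ref{thm:network}.
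\end{proof}

\section{Examples}\label{sec:examples}
We close by checking the hypotheses for several discretizations. The mesh is quasi-uniform throughout, and the connectivity assumption of Lemma~\ref{lem:average} is made wherever that lemma is used.

\begin{example}[Polyharmonic equations]\rm
For $m\le d$, the element of Wang and Xu \cite{WangXu2013} has the shape function space $\mathbb P_m$. Its degrees of freedom are the means of the normal derivatives of order $m-c$ on the subsimplices of codimension $c$, $1\le c\le m$, and those on $\Gamma$ are set to zero. The form is $a_h(u,v)=\sum_T(\nabla^mu,\nabla^mv)_T$.

By the weak continuity proved in \cite{WangXu2013}, $[\nabla^jv]$ has zero mean on a subsimplex of $F$, for every $F\in\mathcal F$ and $j<m$. Hence $\|[\nabla^jv]\|_F\lesssim h_F\|[\nabla^{j+1}v]\|_F$, and (H1) follows from the inverse trace inequality. Lemma~\ref{lem:average} gives (H2).

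The bound \eqref{intro:cost} thus holds for the Morley--Wang--Xu systems in the method of \cite{GuHuang2025}. It also holds for the cubic discretization of the three-dimensional triharmonic equation itself, with no saddle point problem to solve. For arbitrary $m$ and $d$, one can use a symmetric interior penalty method on $V_h=\mathbb P_k(\mathcal T_h)$, $k\ge m$. Then $E_h$ is the identity, and (H1) holds for a sufficiently large fixed penalty parameter.
\end{example}

\begin{example}[Elasticity and trusses]\rm
Let $V_h$ be the vector Lagrange space with zero trace on $\Gamma$, and let $a_h(u,v)=(\mathbb C\sym\grad u,\sym\grad v)_\Omega$, where the elasticity tensor $\mathbb C$ is uniformly bounded and positive definite. All jumps vanish, so (H1) holds without Korn's inequality on $\Omega$. Lemma~\ref{lem:average} gives (H2).

A truss on the edges of $\mathcal T_h$ has the energy
\[
\sum_{e=ab}\kappa_e\big((v_a-v_b)\cdot t_e\big)^2,
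\]
where $t_e$ is a unit tangent vector, and the edge lengths and the stiffnesses $\kappa_e$ are comparable to one. For the piecewise linear interpolant $v$ of the displacements, $|(v_a-v_b)\cdot t_e|=|e|\,|t_e^\intercal(\sym\grad v)t_e|$. The $d(d+1)/2$ numbers $t_e^\intercal(\sym\grad v)t_e$ determine $\sym\grad v$ on a simplex, so the energy is comparable to $\|\sym\grad v\|^2_\Omega$. Connectivity through faces around each vertex is the stiff connectedness assumed in \cite{DaitchSpielman2007,KPSZ2018}. Therefore every stiffly connected, well-shaped truss is solved at the cost \eqref{intro:cost}, in every dimension.
\end{example}

\begin{example}[Discontinuous coefficients]\rm
Consider a plate or an elastic body whose material tensor is comparable to $\alpha_T$ times the identity on $T$. Use the symmetric interior penalty method with harmonically weighted averages and penalties, as in \cite{Dryja2003}. Each weighted flux then carries a factor $\lesssim\alpha_F$, and $\alpha_F\le\alpha_T$. The inverse trace inequality gives (H1) in the weighted norm, for a penalty parameter independent of the $\alpha_T$. Since $E_h$ is the identity, Theorem~\ref{thm:contrast} applies, whatever the size and the pattern of the jumps.
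\end{example}

\begin{remark}\rm
The bounds are asymptotic operation counts in exact arithmetic. The logarithmic factors have not been optimized, and no claim is made about practical running times. The results do not give almost linear cost on strongly graded meshes when $\theta>0$, for arbitrary coefficient jumps when $m\ge3$, or uniformly in the incompressible limit of elasticity.
\end{remark}

\end{document}
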